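\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[DIV=10]{typearea}
\usepackage[colorlinks]{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\tilde O}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}

\title{Maximum Flow in the Congested Clique\\ at the Cost of Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an exact maximum flow in a directed $n$-vertex graph with integer capacities at most $U$ can be computed in $n^{1-2/\omega+o(1)}\log U$ rounds of the congested clique, where $\omega$ is the exponent of matrix multiplication. For $\omega\le 9/4$ this is $n^{1/9+o(1)}\log U$ rounds. The best previous bound was $\Ot(\sqrt n)$, the iteration count of interior point methods. Our algorithm is a Las Vegas reduction from maximum flow to linear algebra over a finite field. It also gives a parallel algorithm with $n^{\omega+o(1)}\log U$ work and $n^{o(1)}\log U$ depth. The main tool is a procedure that samples a base of a linear matroid with prescribed marginals. It lets algebraic methods handle capacities at a cost polynomial in their bit length.
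\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}
The fastest distributed algorithms for exact maximum flow have so far come from the Laplacian paradigm. They run an interior point method and implement every iteration with a distributed Laplacian solver. In the congested clique~\cite{LPPP05}, Forster and de Vos obtained in this way a randomized algorithm with $\Ot(\sqrt n)$ rounds for polynomially bounded capacities~\cite{FV22}, and a deterministic algorithm with $m^{3/7+o(1)}U^{1/7}$ rounds~\cite{FV23}. Here $n$ is the number of vertices, $m$ the number of edges, and $U$ the largest capacity. In both algorithms an iteration takes only $n^{o(1)}$ rounds, so a better solver cannot improve the exponent. The obstacle is the number of iterations.

A much smaller bound is known for finding a single augmenting path. Two $n\times n$ matrices can be multiplied in $n^{1-2/\omega+o(1)}$ rounds~\cite{CKK+19}, and repeated squaring solves reachability within the same bound. Our main result is that the entire maximum flow can be found at this cost.

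\begin{restatable}{theorem}{ThmFlow}\label{thm:main}
There is a Las Vegas algorithm in the congested clique that, given a directed graph $G=(V,E)$ with capacities $u\colon E\to\{1,\dots,U\}$ and vertices $s,t$, computes a maximum $s$-$t$ flow and a minimum $s$-$t$ cut. With high probability it takes $n^{1-2/\omega+o(1)}\log U$ rounds.
\end{restatable}

With the recent bound $\omega\le 9/4$~\cite{Ope26,DLSW26}, this is $n^{1/9+o(1)}\log U$ rounds. The earlier bound $\omega<2.3712$~\cite{DEK+26} gives $O(n^{0.157}\log U)$. Even the schoolbook matrix product gives $n^{1/3+o(1)}\log U$, which is below the square root bound.

The reduction makes no essential use of unbounded local computation, so it also gives a parallel algorithm.

\begin{restatable}{theorem}{ThmParallel}\label{thm:parallel}
There is a Las Vegas PRAM algorithm that computes a maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a directed graph with capacities in $\{1,\dots,U\}$. With high probability it takes $n^{\omega+o(1)}\log U$ work and $n^{o(1)}\log U$ depth.
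\end{restatable}

Both theorems rest on a subroutine for networks in which few edges have a finite capacity (Theorem~\ref{thm:few}). For vertex capacities this subroutine suffices, and the depth becomes polylogarithmic. This case includes bipartite $b$-matching.

\begin{restatable}{theorem}{ThmVertex}\label{thm:vertex}
There is a randomized PRAM algorithm that, given a directed graph with polynomially bounded integer capacities on the vertices and none on the edges, computes a maximum $s$-$t$ flow with high probability, using $n^{\omega+o(1)}$ work and $\poly\log n$ depth.
\end{restatable}

Our algorithms need randomness and do not handle costs. Whether the bound of Theorem~\ref{thm:main} holds deterministically, or for minimum cost flow, is left open.

\subsection{Comparison to Related Work}

\paragraph{Distributed Flow Algorithms}
To our knowledge, the $\Ot(\sqrt n)$ bound of~\cite{FV22} was the best worst-case bound for exact maximum flow in the congested clique. That algorithm implements the method of Lee and Sidford~\cite{LS14}. Unlike ours, it also solves minimum cost flow and works with broadcast communication. The deterministic algorithm of~\cite{FV23} implements the method of M\k{a}dry~\cite{Mad16}, and we use its flow rounding procedure. For polynomially bounded capacities one can also collect the graph at one node in $O(1+m/n)$ rounds. Theorem~\ref{thm:main} is faster than all three once $m\ge n^{10/9+\epsilon}$ for a constant $\epsilon>0$.

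\paragraph{Algebraic Algorithms in the Congested Clique}
Censor-Hillel, Kaski, Korhonen, Lenzen, Paz, and Suomela~\cite{CKK+19} gave the matrix multiplication algorithm that we use. Le Gall~\cite{LG16} computed ranks, determinants, and the \emph{size} of a maximum matching in $n^{1-2/\omega+o(1)}$ rounds. For matrix inversion and for minimum vertex cover in bipartite graphs he obtained the exponent $1-1/\omega$. The vertex cover problem is a special case of minimum cut, so Theorem~\ref{thm:main} improves its exponent to $1-2/\omega$. We need the same improvement for inversion, and derive it from a standard factorization in Lemma~\ref{lm:ops}.

\paragraph{Parallel Flow Algorithms}
Maximum flow with polynomially bounded capacities is in RNC~\cite{KUW86,MVV87,OS93}. These algorithms work with matrices of dimension at least $m$, so on dense graphs their work bounds are at least $n^{2\omega}$. For matchings, Sankowski~\cite{San08} achieved polylogarithmic depth with the work of matrix multiplication. We know of no such result for capacitated flows. At the other end of the trade-off, van den Brand, Gholizadeh, Jiang, and de Vos~\cite{BGJV25} solve minimum cost flow with $\Ot(m+n^{1.5})$ work and $\Ot(\sqrt n)$ depth. The almost-linear time algorithm of~\cite{CKL+22} is highly sequential.

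\paragraph{Algebraic Methods and Capacities}
Determinant-based algorithms usually treat a capacity as that many unit copies. For example, Gabow and Sankowski~\cite{GS13} use matrices whose dimension is the sum of the degree bounds of a $b$-matching instance. Cheung, Lau, and Leung~\cite{CLL13} use dimension $m$ for unit capacity flows. Our matrices have dimension $n^{1+o(1)}$. Networks with few capacitated edges were studied in the sequential setting, with different methods, by Dadush, Orlin, Sidford, and V\'egh~\cite{DOSV26}.

Several of our ingredients are classical. Random linear combinations of columns are the usual way to represent a matroid union, and Narayanan, Saran, and Vazirani~\cite{NSV94} put linear matroid union and intersection in RNC. Lemma~\ref{lm:select} combines the isolation argument of~\cite{MVV87} with the strategy of settling a constant fraction of the elements per phase~\cite{KUW86,San08}. Section~\ref{sc:few} uses the textbook reduction from flows to transportation problems. Sampling edges at several rates is familiar from cut sparsification~\cite{BK15}, although the guarantee we prove for directed graphs is a different one.

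\subsection{Technical Overview}
We first describe how to handle large capacities on about $n$ edges, and then how to handle capacities on all edges.

\paragraph{Capacities Through Repeated Doubling}
Suppose that $\Ot(n)$ edges have finite capacities. We write all numbers in binary and normalize them. Feasibility then asks for a point in the base polytope of an $n\times\Ot(n)$ matrix, in which given pairs of coordinates sum to given powers of $1/2$.

To see the idea, take a single point $x$ whose coordinates are powers of $1/2$. We contract the columns with $x(c)=1$. The other coordinates are at most $1/2$, so after doubling they lie in the base polytope of the union of the contracted matroid with itself. We repeat this until no columns are left. Taking the union doubles the number of rows. However, the number of rows always equals the sum of the current coordinates, so it never exceeds the number of columns. Each bit of the capacities therefore costs only a few matrix operations.

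\paragraph{From Samples to Flow Values}
We now undo these steps. A base of the union splits into two bases, and we keep one of them at random. The result is a random base whose expectation corresponds to a feasible flow. From $O(\log n)$ samples we learn this flow on every capacitated edge, up to an eighth of its permitted range. So we can halve all ranges at once and remain feasible. After $O(\log n)$ repetitions the ranges are single integers.

\paragraph{Capacities on All Edges}
Directed graphs have no cut sparsifiers, and we do not try to remove edges. Instead we build a random network that may be dense, but has only $\Ot(n)$ finite capacities. With high probability it can route every demand that the input graph can. A flow in it may overload an input edge badly, but the \emph{expected} congestion is $O(\log^2 n)$, no matter how the flow is chosen.

With few samples we cannot learn the expected flow on all $n^2$ edges. We can learn its row and column sums in each block of a $K\times K$ partition of the adjacency matrix. Once these sums are fixed, the blocks are independent routing problems, and we solve them recursively. For a suitable $K=n^{o(1)}$, the total congestion is $n^{o(1)}$.

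\paragraph{Maximum Flow}
Dividing such a flow by its congestion gives an $n^{o(1)}$-approximate maximum flow. We round it, augment, and continue in the residual graph. Capacity scaling accounts for the factor $\log U$.

\section{Preliminaries}\label{sc:prelim}
We fix the models and the matrix operations on which our algorithms are built. We then collect the facts we need about base polytopes and flows.

\subsection{The Computational Model}
The congested clique has one node for each of the $n$ input vertices. In a round, every node may send a different message of $O(\log n)$ bits to every other node. Local computation is free, and nodes have private random bits. A node initially knows its incident edges and their capacities, and finally has to know the flow on them. After one round we may assume that the nodes are numbered $1,\dots,n$. If every node is the source and the destination of at most $hn$ messages, then all messages can be delivered in $O(1+h)$ rounds~\cite{Len13}. On the PRAM we use words of $O(\log(nU))$ bits.

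The letter $n$ always refers to the input graph, also inside recursive calls. We assume that $n$ is sufficiently large and that $U\ge2$. The notation $\Ot$ hides powers of $\log n$. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance, and we take union bounds over polynomially many such events without comment. A subroutine that is called on a possibly invalid input is stopped when it exceeds its resource bounds.

\subsection{Matrix Operations}
We compute over a prime field $\F$ whose order is a sufficiently large polynomial in $n$. Random field elements are uniform and independent. By the Schwartz--Zippel lemma, a nonzero polynomial of degree $\poly(n)$ is w.h.p.\ nonzero at a random point.

Let $\omega$ be the matrix multiplication exponent over $\mathbb Q$, which equals the exponent over $\mathbb C$. We fix a constant $\tau>\omega$. As usual, a bound with $\omega$ and $o(1)$ in the exponent means that the corresponding bound holds for every such $\tau$. A fixed rational bilinear algorithm achieves the exponent $\tau$, and it remains valid modulo every sufficiently large prime.

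A \emph{matrix operation of size $N$} acts on matrices with $O(N)$ rows and columns and $O(\log n)$-bit entries. It is a product, an inversion, or a rank computation over $\F$, or a bookkeeping step. The bookkeeping steps are entrywise arithmetic and random choices, row sums, transposition, selecting or concatenating rows and columns, and computations on $O(N)$ numbers that take $\Ot(N)$ work and $\Ot(1)$ depth.

\begin{lemma}\label{lm:ops}
Let $k,T,N\le\poly(n)$. Consider $k$ independent computations, each consisting of $T$ matrix operations of size $N$. W.h.p.\ they can be carried out in
\[ \Ot\bigl(T\,N^{1-2/\tau}\,(1+kN^2/n^2)\bigr) \]
rounds of the congested clique, and with $\Ot(kTN^\tau)$ work and $\Ot(T)$ depth on a PRAM.
\end{lemma}
\begin{proof}
We give each computation a virtual clique with $O(N)$ nodes, in which node $i$ stores the $i$-th row and column of every matrix. We spread the virtual nodes evenly over the real ones. In one virtual round, a real node sends and receives $O(kN^2/n+N)$ messages, which takes $O(1+kN^2/n^2)$ rounds. Bookkeeping takes $O(1)$ virtual rounds, and a product takes $O(N^{1-2/\tau})$ virtual rounds~\cite{CKK+19}.

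To invert $A\in\F^{N\times N}$, we use Krylov matrices, as in~\cite{KP91}. Choose a random matrix $R$ and random vectors $a,b$, and put $C=AR$. Let $K_a$ have the rows $a^TC^i$ and let $K_b$ have the columns $C^ib$, for $0\le i<N$. Both are computed with $O(\log N)$ products by doubling. The matrix $H=K_aCK_b$ has entries $a^TC^{i+j+1}b$, so it is described by $2N-1$ field elements. Every virtual node learns these and inverts $H$ locally.

If $A$ is singular, then so is $H$. Otherwise $\det H$ is a polynomial of degree $O(N^2)$ in $R,a,b$. This polynomial is nonzero, because we can make $C$ a cyclic shift and take $a=b=e_1$. So w.h.p.\ $H$ is nonsingular, and then $A^{-1}=RK_bH^{-1}K_a$.

For the rank, take random matrices $R$ and $R'$ such that $RAR'$ is $r\times r$. This product is singular if $A$ has rank less than $r$, and w.h.p.\ nonsingular otherwise. Binary search over $r$ gives the rank.

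On a PRAM, a product takes $O(N^\tau)$ work and $O(\log N)$ depth. Over a field of sufficiently large characteristic, randomized inversion takes $\Ot(N^\tau)$ work and $\Ot(1)$ depth~\cite{KP91}. Its result can be checked with one product, and the rank is found as above.
\end{proof}

\subsection{Base Polytopes}
A \emph{base} of a matrix $A$ with $r$ rows is a set of $r$ linearly independent columns. For $r=0$, the empty set is the only base. The \emph{base polytope} $P(A)$ is the real convex hull of the indicator vectors of the bases. The coordinates of a point of $P(A)$ lie in $[0,1]$ and sum to $r$.

\begin{lemma}\label{lm:edmonds}
Let $A$ have $N$ columns and let $y\in P(A)$. Suppose we are given disjoint pairs of columns, such that $y(c)+y(c')\le1$ for each pair $\{c,c'\}$. Then $y$ is a convex combination of at most $N+1$ bases, none of which contains both columns of a pair.
\end{lemma}
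\begin{proof}
By the matroid intersection theorem of Edmonds~\cite{Edm70}, a point that lies in the independent set polytopes of two matroids is a convex combination of common independent sets. We apply this to the column matroid of $A$ and the partition matroid defined by the pairs. The coordinates of $y$ sum to $r$, so all sets in the combination have size $r$. Carath\'eodory's theorem bounds their number.
\end{proof}

\subsection{Flow Problems}
Input graphs are directed and have no loops or parallel edges. We write $\delta^+(S)$ and $\delta^-(S)$ for the edges leaving and entering a vertex set $S$. For a vector $f$ and a set $D$ of indices, $f(D)$ denotes $\sum_{e\in D}f_e$.

A \emph{demand} is a real vector $\sigma$ on the vertices with sum zero. A vector $f$ on the edges \emph{routes} $\sigma$ if $f(\delta^-(v))-f(\delta^+(v))=\sigma(v)$ for all $v$. Given capacities $u$, we say that $\sigma$ is \emph{routable with congestion $\kappa$} if it is routed by some $f$ with $0\le f\le\kappa u$. For $\kappa=1$ we just say \emph{routable}.

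We use three standard facts~\cite{Sch03}. First, $\sigma$ is routable if and only if $-\sigma(S)\le u(\delta^+(S))$ for all $S$. Second, a nonnegative flow decomposes into cycles and paths, where the paths lead from vertices of negative demand to vertices of positive demand. Third, a fractional matching in a bipartite graph is a convex combination of matchings.

Finally, we need Cohen's parallel flow rounding algorithm, which Forster and de Vos implemented in the congested clique.

\begin{lemma}[{\cite{Coh95}, \cite[Lemma 4.2]{FV23}}]\label{lm:round}
Let $f$ be an $s$-$t$ flow whose entries are multiples of $\Delta$, where $1/\Delta\le\poly(n)$ is a power of two. One can round every $f_e$ to $\lfloor f_e\rfloor$ or $\lceil f_e\rceil$ so as to obtain an $s$-$t$ flow of at least the same value. This takes $\Ot(1)$ rounds of the congested clique, or $\Ot(n^2)$ work and $\Ot(1)$ depth.
\end{lemma}

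\section{Sampling from Base Polytopes}\label{sc:sampling}
This section contains the algebraic part of the algorithm. We begin with a routine that chooses one of two candidates for each column of a square matrix, so that the result is nonsingular.

\begin{lemma}\label{lm:select}
Let $X,Y\in\F^{r\times r}$, with columns $X_i$ and $Y_i$. For $S\subseteq\{1,\dots,r\}$, let $M_S$ be the matrix whose $i$-th column is $Y_i$ if $i\in S$ and $X_i$ otherwise. Suppose that some $M_S$ is nonsingular. Then there is a Las Vegas algorithm that finds such a set $S$ and w.h.p.\ uses $\Ot(1)$ matrix operations of size $r$.
\end{lemma}
\begin{proof}
The algorithm works in phases. In a phase we choose $w\in\{0,1\}^r$ uniformly at random. Let $\mathcal S$ be the family of sets of minimum weight $w(S)$ among those with $\det M_S\ne0$. We call an index \emph{decided} if it belongs to all sets of $\mathcal S$ or to none of them.

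Each index $i$ is decided with probability at least $1/2$. Indeed, fix the other weights. Then there is at most one value of $w_i$ for which the lightest nonsingular choice containing $i$ ties with the lightest one avoiding $i$.

We show below how to find the decided indices. If $i$ belongs to all sets of $\mathcal S$, we overwrite $X_i$ by $Y_i$. If it belongs to none, we overwrite $Y_i$ by $X_i$. This does not change $M_S$ for $S\in\mathcal S$, so a nonsingular choice still exists. After $O(\log n)$ phases, w.h.p.\ every index has been decided at least once. Then $X=Y$ is nonsingular, and the first decision for each index gives the required set. We certify the answer by computing and checking an inverse, and we restart if anything fails.

\emph{Recognizing the decided indices.}
Choose a random $z\in\F^r$, let $\xi$ be an indeterminate, and put $M(\xi)=X+Y\diag(z_i\xi^{w_i})$. Writing $z^S=\prod_{i\in S}z_i$, multilinearity and Cramer's rule give
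\[
\det M(\xi)=\sum_S \det(M_S)\,z^S\xi^{w(S)},\qquad
\bigl(M(\xi)^{-1}X\bigr)_{ii}=\frac{\sum_{S\not\ni i}\det(M_S)\,z^S\xi^{w(S)}}{\det M(\xi)}.
\]
In particular, $M(1)$ is nonsingular w.h.p. Let $Q(z)=\sum_{S\in\mathcal S}\det(M_S)z^S$, and let $Q_i(z)$ be the part of this sum with $i\notin S$. W.h.p., each of $Q$, $Q_i$, and $Q-Q_i$ is nonzero at $z$ unless it is the zero polynomial. Then the Laurent expansion of $(M(\xi)^{-1}X)_{ii}$ at $\xi=0$ has constant coefficient $Q_i(z)/Q(z)$. This value is $0$ exactly if $i$ belongs to all sets of $\mathcal S$, and it is $1$ exactly if $i$ belongs to none. So it suffices to compute the constant coefficient of $M(\xi)^{-1}$.

\emph{Computing the constant coefficient.}
Put $T=M(1)^{-1}M(0)$. Since $M(\xi)$ is affine in $\xi$, we have $M(\xi)=M(1)\bigl(T+\xi(I-T)\bigr)$. By repeated squaring we compute $C=T^q$ for some $q\ge r$. Then $\F^r=\ker C\oplus\im C$, both summands are invariant under $T$, and $T$ is nilpotent on the first and invertible on the second. On $\ker C$,
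\[
\bigl(T+\xi(I-T)\bigr)^{-1}=\sum_{k=0}^{r-1}(-T)^k(I-T)^{-k-1}\xi^{-k-1},
\]
which has no constant term. On $\im C$, the inverse is a power series with constant term $T^{-1}$. The coefficient we want is therefore $T^DM(1)^{-1}$, where the Drazin inverse $T^D$ is zero on $\ker C$ and inverts $T$ on $\im C$.

To compute $T^D$, let $\rho$ be the rank of $C$, and choose random $R\in\F^{r\times\rho}$ and $R'\in\F^{\rho\times r}$. The matrix $CTC$ has rank $\rho$, so w.h.p.\ $R'CTCR$ is nonsingular. In that case the columns of $CR$ span $\im C$. The matrix
\[ Z=CR\,(R'CTCR)^{-1}R'C \]
vanishes on $\ker C$ and satisfies $ZT(CR)=CR$. Hence $Z=T^D$. For $\rho=0$ we simply have $T^D=0$. Altogether a phase takes $O(\log n)$ matrix operations.
\end{proof}

Given disjoint pairs of columns of $A$, \emph{merging} them means replacing each pair $\{c,c'\}$ by the single column $A_c+zA_{c'}$, with a fresh random $z\in\F$ for each pair. If $y$ is a vector indexed by the columns, we give the merged column the value $y(c)+y(c')$.

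\begin{lemma}\label{lm:merge}
Let $A$, $y$, and the pairs be as in Lemma~\ref{lm:edmonds}, and let $A'$ and $y'$ be obtained by merging the pairs.
\begin{enumerate}
\item W.h.p.\ $y'\in P(A')$.
\item From any base of $A'$ one can obtain a base of $A$ by replacing each merged column in it by one of its two original columns. A Las Vegas algorithm finds such a replacement, w.h.p.\ with $\Ot(1)$ matrix operations of size $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y$ as in Lemma~\ref{lm:edmonds}. For a base $B$ in this combination, let $B'$ be obtained by replacing each paired column by the corresponding merged column. Then $|B'|=|B|$. The determinant of $B'$ is a polynomial in the random multipliers, and one of its coefficients is the determinant of $B$, up to sign. So w.h.p.\ all of the at most $N+1$ sets $B'$ are bases of $A'$. Their convex combination, with the same coefficients, is $y'$.

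For the second claim, a suitable replacement exists by multilinearity of the determinant. Lemma~\ref{lm:select} finds one, where we take $X_i=Y_i$ for the columns that were not merged.
\end{proof}

We call the second operation \emph{unmerging}. We can now prove the main result of this section.

\begin{theorem}\label{thm:sample}
Let $A$ be a matrix with at most $N$ rows and columns. Suppose its columns are partitioned into pairs $q=\{q_0,q_1\}$, and each pair has a level $j(q)\in\{0,\dots,J\}$, where $J=O(\log n)$. Call a point $x\in P(A)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
x(q_0)+x(q_1)=2^{-j(q)}\quad\text{for every pair }q.
\end{equation}
Suppose that an admissible point exists. With $\Ot(1)$ matrix operations of size $N$, one can compute numbers $\pi_q$ such that w.h.p.\ some admissible point $x$ satisfies
\begin{enumerate}
\item $|2^{j(q)}x(q_1)-\pi_q|\le1/8$ for every pair $q$, and
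\item $2^{J}x(q_1)=\pi_q\in\{0,1\}$ for every pair $q$ of level $J$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $x^*$ be an admissible point. We use it only in the analysis. Let $\mathcal C_j$ be the set of columns in pairs of level at least $j$.

\emph{The forward pass.}
We construct matrices $A_0=A,A_1,\dots,A_J$. The columns of $A_j$ are indexed by $\mathcal C_j$, and w.h.p.
\begin{equation}\label{eq:inv}
2^jx^*|_{\mathcal C_j}\in P(A_j).
\end{equation}
This holds for $j=0$. For $j=0,\dots,J$ we do the following.
\begin{enumerate}
\item We merge the pairs of level $j$ in $A_j$. Let $A_j'$ be the result and let $D_j$ be the set of merged columns. In the point~\eqref{eq:inv}, each of these pairs has total value $1$. By Lemma~\ref{lm:merge}, w.h.p.\ $P(A'_j)$ contains the point that equals $1$ on $D_j$ and equals $y_j:=2^jx^*|_{\mathcal C_{j+1}}$ elsewhere. Every base in a convex combination for this point contains $D_j$. In particular, the columns in $D_j$ are independent.

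\item We contract $D_j$. That is, we append random columns to $D_j$ to get a square matrix $R$, which is nonsingular w.h.p. In $R^{-1}A'_j$, the columns of $D_j$ are the first $|D_j|$ unit vectors. We delete these columns and the first $|D_j|$ rows, and call the result $A''_j$. A set $B\subseteq\mathcal C_{j+1}$ is a base of $A''_j$ if and only if $B\cup D_j$ is a base of $A'_j$. Hence $y_j\in P(A''_j)$.

\item If $j<J$, we form the block diagonal matrix $A''_j\oplus A''_j$, whose base polytope contains $(y_j,y_j)$. We merge the two copies of each column and call the result $A_{j+1}$. All columns in $\mathcal C_{j+1}$ have level greater than $j$, so $y_j\le1/2$. Thus Lemma~\ref{lm:merge} applies, and w.h.p.\ $2y_j\in P(A_{j+1})$. This is~\eqref{eq:inv} for $j+1$.
\end{enumerate}
Each of these matrices has at most $2N$ columns and a nonempty base polytope. So each has at most $2N$ rows, and the pass takes $O(J)$ matrix operations of size $N$. From now on we assume that the pass succeeded, and we regard its matrices as fixed.

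The matrix $A'_J$ has no columns other than $D_J$, so $D_J$ is a base of it. We unmerge $D_J$ once, and we fix the resulting base $B_J$ of $A_J$.

\emph{A backward pass.}
For $j=J-1,\dots,0$, we turn the base $B_{j+1}$ of $A_{j+1}$ into a base $B_j$ of $A_j$.
\begin{enumerate}
\item We unmerge $B_{j+1}$ into a base of $A''_j\oplus A''_j$. Such a base consists of a base of each block. So we obtain a partition of $B_{j+1}$ into two bases of $A''_j$.
\item We choose one of the two parts with a fair coin. Together with $D_j$ it forms a base of $A'_j$.
\item We unmerge this base to obtain $B_j$.
\end{enumerate}
Let $x$ be the expectation of the indicator vector of $B_0$. Since $B_0$ is always a base of $A$, we have $x\in P(A)$.

Consider a pair $q$ of level $j$. The base $B_j$ contains exactly one of $q_0$ and $q_1$. For $i<j$, a column of $q$ can belong to $B_i$ only if it belongs to $B_{i+1}$, and in that case it is kept with probability exactly $1/2$. Therefore
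\[ x(q_b)=2^{-j}\Pr[q_b\in B_j]\qquad\text{for }b\in\{0,1\}, \]
and $x$ is admissible.

We run $O(\log n)$ independent backward passes, and let $\pi_q$ be the fraction of them in which $q_1\in B_{j(q)}$. Hoeffding's inequality gives the first claim. The second holds because all passes start from the same base $B_J$. Each pass unmerges $2J$ times, so we use $\Ot(1)$ matrix operations in total.
\end{proof}

\section{Networks with Few Bounded Edges}\label{sc:few}
We now apply Theorem~\ref{thm:sample} to flows. A \emph{network} is a directed graph with an integral demand $\sigma$ and two kinds of edges. A \emph{bounded} edge $e$ has an interval $[\ell_e,h_e]$ with integer endpoints, which may be negative. A \emph{free} edge has the interval $[0,\infty)$. A flow is \emph{feasible} if it routes $\sigma$ and respects all intervals. A vector on the bounded edges is \emph{extendable} if it is the restriction of a feasible flow.

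The \emph{size} of a network is the number of vertices plus the number of bounded edges. The free edges do not count. They are given by their adjacency matrix.

\begin{theorem}\label{thm:few}
Consider a network of size $N\le\poly(n)$ that has a feasible flow, and whose demands and finite interval endpoints are polynomially bounded. W.h.p.\ one can compute an integral extendable vector with $\Ot(1)$ matrix operations of size $\Ot(N)$.
\end{theorem}
\begin{proof}
Let $w_e=h_e-\ell_e$ be the \emph{width} of a bounded edge. We show how to shrink the intervals so that a feasible flow still exists, every width of at least $8$ is halved, and every smaller width becomes zero. The theorem follows by repeating this $O(\log n)$ times.

\emph{A transportation problem.}
Choose $J=O(\log n)$ with $2^J>\|\sigma\|_\infty+\sum_e(|\ell_e|+|h_e|)$. In this proof, $\delta^+$ and $\delta^-$ refer to bounded edges only. For each vertex $v$, define the integer
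\[ \mu_v=2^J-\sigma(v)+\ell(\delta^-(v))-h(\delta^+(v)), \]
which satisfies $0<\mu_v<2^{J+1}$. For a vector $g$ with $\ell\le g\le h$, define the \emph{supply} of $v$ as
\begin{align}
s_g(v)&=\mu_v+\sum_{e\in\delta^-(v)}(g_e-\ell_e)+\sum_{e\in\delta^+(v)}(h_e-g_e)\label{eq:supply}\\
&=2^J-\sigma(v)+g(\delta^-(v))-g(\delta^+(v)).\notag
\end{align}
By the second line, $g$ is extendable if and only if some nonnegative flow on the free edges has net outflow $s_g(v)-2^J$ at every $v$. By path decomposition, this holds if and only if the supplies can be shipped along free paths, possibly of length zero, so that every vertex receives exactly $2^J$.

\emph{The matrix.}
We write every $\mu_v$ and every $w_e$ as a sum of powers of two, which we call its \emph{pieces}. We use the binary expansion, except that a width smaller than $8$ is written as a sum of ones. There are $O(N\log n)$ pieces. A piece of value $2^{J-j}$ becomes a pair $q=\{q_0,q_1\}$ of columns of level $j$.

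Every column is \emph{located} at a vertex. For a piece of $\mu_v$, both columns are located at $v$. For a piece of $w_e$, the column $q_0$ is located at the tail of $e$ and $q_1$ at its head.

The matrix $A$ has one row for each vertex. A column located at $v$ has random entries in the rows of the vertices reachable from $v$ along free edges, including $v$ itself, and zeros elsewhere. We find these rows by repeated squaring of the adjacency matrix.

For a nonnegative vector $x$ that satisfies~\eqref{eq:adm}, put
\[ g^x_e=\ell_e+2^J\sum_{q\text{ piece of }w_e}x(q_1). \]
Then $\ell\le g^x\le h$. By~\eqref{eq:supply}, the values $2^Jx(c)$ of the columns $c$ located at $v$ sum to $s_{g^x}(v)$.

\emph{Admissible points give extendable vectors.}
A base of $A$ has a nonzero determinant, so its columns can be matched to the rows along nonzero entries. Let $x$ be admissible, write it as a convex combination of bases, and take the same combination of these matchings. The result distributes the amount $x(c)$ of each column $c$ among the vertices reachable from its location, and every vertex receives $1$. Multiplying by $2^J$ shows that $g^x$ is extendable.

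\emph{An admissible point exists w.h.p.}
Fix an extendable vector $g$ before choosing the random entries. Choose $x\ge0$ that satisfies~\eqref{eq:adm} and $g^x=g$, for instance by dividing all pieces of an edge in the same proportion. Consider the bipartite graph between columns and rows that is formed by the positions of the random entries. A shipment for $g$, divided by $2^J$, gives edge weights in this graph that sum to $x(c)\le1$ at each column $c$ and to $1$ at each row.

This fractional matching is a convex combination of matchings that cover all rows. By Carath\'eodory's theorem, $x$ is a convex combination of $O(N\log n)$ column sets, each of which can be perfectly matched to the rows. The determinant of such a set is a nonzero polynomial in the random entries. So w.h.p.\ all these sets are bases, and $x\in P(A)$.

\emph{Shrinking the intervals.}
We apply Theorem~\ref{thm:sample} and compute
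\[ \tilde g_e=\ell_e+\sum_{q\text{ piece of }w_e}2^{J-j(q)}\pi_q. \]
W.h.p.\ there is an admissible $x$ with $|\tilde g_e-g^x_e|\le w_e/8$ for all $e$. If $w_e<8$, then all pieces of $w_e$ have level $J$, so $g^x_e=\tilde g_e$ is an integer. In this case we replace the interval by the single point $\tilde g_e$. Otherwise we intersect it with
\[ \bigl[\lfloor\tilde g_e-w_e/8\rfloor,\ \lceil\tilde g_e+w_e/8\rceil\bigr], \]
which leaves a width of at most $w_e/4+2\le w_e/2$. The extendable vector $g^x$ lies in the new intervals, so a feasible flow still exists.
\end{proof}

\section{Routing with Low Congestion}\label{sc:routing}
In this section all edges have capacities. We first replace a graph by a random network of near-linear size. We use this network to split a routing problem into independent parts, and then we recurse.

Let $G=(V,E)$ be a graph with at most $n^2$ vertices and with positive integer capacities $u$ of total at most $n^8$. Put $I=\lceil8\log_2n\rceil$. For $i=0,\dots,I$, let $E_i$ contain each edge $e$ independently with probability $\min\{1,u_e/2^i\}$. In particular, $E_0=E$. For an integer parameter $\lambda$, the graph $H(G,u)$ consists of the vertices $V$ together with:
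\begin{itemize}
\item for each $v\in V$ and each $i$, two new vertices $v_i^+$ and $v_i^-$, and bounded edges $(v,v_i^+)$ and $(v_i^-,v)$ with the interval $[0,\lambda2^i]$;
\item for each $i$ and each $(v,w)\in E_i$, the free edges $(v_i^+,w)$ and $(v,w_i^-)$.
\end{itemize}
Its size is $O(|V|\log n)$. We extend demands on $V$ by zero to the new vertices.

\begin{lemma}\label{lm:relax}
For a suitable $\lambda=O(\log n)$, the following holds.
\begin{enumerate}
\item W.h.p., every demand that is routable in $G$ is routable in $H(G,u)$.
\item Let $\hat u_e=2\lambda\sum_{i\colon e\in E_i}2^i$. Every demand on $V$ that is routable in $H(G,u)$ is routed in $G$ by a flow $f$ with $0\le f\le\hat u$. Moreover, $\E[\hat u_e]\le2\lambda(I+1)u_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the second claim, take a flow in $H(G,u)$. We assign to $e=(v,w)$ the total flow on the free edges $(v_i^+,w)$ and $(v,w_i^-)$, over all $i$ with $e\in E_i$. This routes the same demand. Each of these free edges carries at most $\lambda2^i$, because $v_i^+$ has only one incoming edge and $w_i^-$ has only one outgoing edge. The bound on the expectation follows from $\Pr[e\in E_i]\le u_e/2^i$.

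For the first claim, let $X,Y\subseteq V$ be disjoint, and let $u(X,Y)$ be the total capacity of the edges from $X$ to $Y$. The probability that $E_i$ contains none of these edges is at most $\exp(-u(X,Y)/2^i)$. There are at most $(2n^2)^k$ choices of $(X,Y)$ with $|X\cup Y|=k$. By a union bound, there is an integer $\gamma=O(\log n)$ such that w.h.p., for all $i$, $X$, and $Y$,
\begin{equation}\label{eq:hit}
E_i\text{ has no edge from $X$ to $Y$}\quad\Longrightarrow\quad u(X,Y)\le\gamma2^i|X\cup Y|.
\end{equation}
With $E_{I+1}=\emptyset$, this also holds for $i=I+1$, since $u(E)\le2^I$. We assume~\eqref{eq:hit} and set $\lambda=8\gamma$.

Fix $S\subseteq V$, and let $Z_i$ be the set of endpoints of the edges in $E_i\cap\delta^+(S)$. The set $Z_0$ contains both endpoints of every edge in $\delta^+(S)$. For $v\in Z_0$, let $d(v)$ be the largest $i$ with $v\in Z_i$. Put $W_i=\{v\in Z_0: d(v)\ge i\}$.

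Consider the edges $(v,w)\in\delta^+(S)$ with $i=d(v)\le d(w)$. They lead from $X=\{v\in S\cap Z_0:d(v)=i\}$ to $Y=W_i\setminus S$. No edge of $E_{i+1}$ leads from $X$ to $Y$, because $X$ is disjoint from $Z_{i+1}$. By~\eqref{eq:hit}, their total capacity is at most $\gamma2^{i+1}|W_i|$. The same bound holds, symmetrically, for the edges with $i=d(w)\le d(v)$. Summing over $i$ gives
\begin{equation}\label{eq:cut}
u(\delta^+(S))\le4\gamma\sum_{i=0}^I2^i|W_i|\le8\gamma\sum_{v\in Z_0}2^{d(v)}\le\lambda\sum_{i=0}^I2^i|Z_i|.
\end{equation}

Now let $\sigma$ be routable in $G$. We check the cut condition in $H(G,u)$. Let $S'$ be a vertex set that no free edge leaves, and let $S=S'\cap V$. For every $(v,w)\in E_i\cap\delta^+(S)$ we must have $v_i^+\notin S'$ and $w_i^-\in S'$. So the edges $(v,v_i^+)$ and $(w_i^-,w)$ both leave $S'$. Each vertex of each $Z_i$ thus contributes its own edge of capacity $\lambda2^i$ to the cut. By~\eqref{eq:cut}, the capacity leaving $S'$ is at least $u(\delta^+(S))\ge-\sigma(S)=-\sigma(S')$.
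\end{proof}

For the rest of the paper we fix the parameters
\[
L=\lceil\log^{1/3}n\rceil,\qquad K=\lceil n^{1/L}\rceil,\qquad \alpha=4\lambda(I+1),\qquad \beta=\alpha^{16L}+1.
\]
Then $\alpha=O(\log^2n)$, $K=2^{O(\log^{2/3}n)}$, and $\beta^L=2^{O(\log^{2/3}n\log\log n)}$. In particular, $K$ and $\beta^L$ are $n^{o(1)}$.

\begin{lemma}\label{lm:split}
Let $G=(V,E)$ have at most $n$ vertices and integer capacities $u$ in $[3n,n^5]$, and let $\sigma$ be an integral routable demand. Let $G_c=(V_c,E^c)$ be subgraphs whose edge sets partition $E$, given by the capacity matrix of their disjoint union. Suppose that $N=|V|+\sum_c|V_c|\le n^2$. With $\Ot(K^2)$ matrix operations of size $\Ot(N)$, one can w.h.p.\ compute integral demands $\sigma_c$ on $V_c$, such that $\sum_c\sigma_c=\sigma$ and each $\sigma_c$ is routable in $G_c$ with congestion $\beta$.
\end{lemma}
\begin{proof}
Let $G'$ be the disjoint union of the graphs $G_c$, and write $(v,c)$ for the copy of $v$ in $G_c$. A \emph{split} is a real vector $g$ on the vertices of $G'$ with $\sum_cg(v,c)=\sigma(v)$ for all $v\in V$. A split is \emph{$\kappa$-good} if, as a demand, it is routable in $G'$ with congestion $\kappa$. Our task is to find an integral $\beta$-good split.

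We maintain an integer $\kappa\le\alpha^{16L}\le n$ and a box $\mathcal Q$, which is a product of intervals with integer endpoints. The invariant is that $\mathcal Q$ contains a $\kappa$-good split. Let $w$ be the largest width of an interval of $\mathcal Q$. Initially $\kappa=1$ and all intervals are $[-n^7,n^7]$. The invariant holds, since we can restrict a flow that routes $\sigma$ to the subgraphs $G_c$.

\emph{A trial.}
We sample $H(G',\kappa u)$ and add the vertices $V$. For each copy $(v,c)$ we add a bounded \emph{link} edge from $(v,c)$ to $v$, whose interval is the corresponding interval of $\mathcal Q$. The demand is $\sigma$ on $V$ and zero elsewhere. The link values of the feasible flows in this network are exactly the splits in $\mathcal Q$ that are routable in $H(G',\kappa u)$. By the invariant and Lemma~\ref{lm:relax}, a feasible flow exists w.h.p.

We run the algorithm of Theorem~\ref{thm:few} on this network. The trial \emph{succeeds} if the output is an integral extendable vector, which happens w.h.p. The link values then form an integral split $g\in\mathcal Q$. By Lemma~\ref{lm:relax}, $g$ is routed in $G'$ by a flow $f$ with $0\le f\le\hat u$, where $\hat u$ refers to the capacities $\kappa u$. For the analysis we fix one such $f$ for each successful outcome. The algorithm does not compute it.

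Let $\bar g$ and $\bar f$ be the expectations of $g$ and $f$, conditioned on success. By linearity, $\bar g$ is a split in $\mathcal Q$ and $\bar f$ routes $\bar g$. A trial succeeds with probability at least $1/2$, so
\[ 0\le\bar f\le2\E[\hat u]\le\alpha\kappa u. \]
Thus $\bar g$ is $\alpha\kappa$-good.

\emph{A phase.}
We run $O(K^2\log n)$ independent trials, and let $\tilde g$ be the average of their splits. W.h.p.\ all trials succeed. Conditioned on this event, the splits are independent, lie in $\mathcal Q$, and have mean $\bar g$. By Hoeffding's inequality, w.h.p.\ $\|\tilde g-\bar g\|_\infty\le w/K$. We intersect the interval of each coordinate $(v,c)$ with
\[ \bigl[\lfloor\tilde g(v,c)-w/K\rfloor,\ \lceil\tilde g(v,c)+w/K\rceil\bigr], \]
and we multiply $\kappa$ by $\alpha$. The new box contains $\bar g$, so the invariant is preserved. Its width is at most $2w/K+2$.

We perform $16L$ phases. Since $K\ge8$, we have $(K/2)^{16L}\ge K^{8L}\ge n^8$. The final width is therefore at most
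\[ 2n^7(2/K)^{16L}+\frac{2}{1-2/K}<4. \]
As it is an integer, it is at most $3$. At this point $\kappa=\beta-1$.

\emph{The output.}
We run one more trial and return its integral split $g$. It remains to show that $g$ is $\beta$-good. We know that $g$ is routed by some flow $f\ge0$. By the invariant, $\mathcal Q$ also contains a split $g'$ that is routed by a flow $f'$ with $0\le f'\le\kappa u$. Moreover, $\|g-g'\|_\infty\le3$.

Within each $G_c$, decompose $f-f'$ into paths and cycles, where an edge with a negative value is traversed backwards. The paths have total value at most $3|V_c|\le3n$. We add only the paths to $f'$. The resulting flow routes $g$. On every edge it lies between $f'_e$ and $f_e$, so it is nonnegative. It is also at most $f'_e+3n\le(\kappa+1)u_e=\beta u_e$.

There are $\Ot(K^2)$ trials in total, and each one applies Theorem~\ref{thm:few} to a network of size $O(N\log n)$.
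\end{proof}

\begin{theorem}\label{thm:route}
Let $G=(V,E)$ have $n$ vertices and integer capacities $u$ in $[3n,n^4]$, and let $\sigma$ be an integral routable demand. W.h.p.\ one can compute an integral flow that routes $\sigma$ with congestion $\beta^L$. This takes $n^{1-2/\tau+o(1)}$ rounds of the congested clique, or $n^{\tau+o(1)}$ work and $n^{o(1)}$ depth.
\end{theorem}
\begin{proof}
We partition $V$ recursively, each time cutting a part into at most $K$ parts of nearly equal size. At depth $d$ there are at most $K^d$ parts, each of size at most $n_d=\lceil n/K^d\rceil$. At depth $L$ the parts are single vertices. For parts $X$ and $Y$ of depth $d$, possibly equal, the \emph{block} $(X,Y)$ is the subgraph with vertex set $X\cup Y$ that consists of the edges from $X$ to $Y$. The edges of a block are partitioned by at most $K^2$ blocks of depth $d+1$.

For $d=0,\dots,L$, we compute an integral demand for each block of depth $d$. These demands sum to $\sigma$, and each is routable in its block with congestion $\beta^d$. For $d=0$ we take $\sigma$ itself. To get from $d$ to $d+1$, we apply Lemma~\ref{lm:split} to all blocks of depth $d$ in parallel, with the capacities $\beta^du\le n^5$.

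A block of depth $L$ contains at most one edge. If it contains none, its demand is zero. Otherwise its demand specifies an integral flow value in $[0,\beta^Lu_e]$ on its edge $e$. These values form the required flow.

At depth $d<L$ there are $k\le K^{2d}$ calls. Each consists of $\Ot(K^2)$ matrix operations of size $N=\Ot(Kn_d)\le n^{1+o(1)}$. Since $K^L\le2^Ln$, we have $K^dn_d\le n+K^d\le n^{1+o(1)}$. Hence
\[ kN^2\le n^{2+o(1)}\qquad\text{and}\qquad kN^\tau=kN^2\cdot N^{\tau-2}\le n^{\tau+o(1)}. \]
Lemma~\ref{lm:ops} gives the claimed bounds for each of the $L$ depths.

In the congested clique we also have to move the inputs and outputs of the calls. Each capacity belongs to one block of each depth, and each demand entry is passed from a block to one of its children. So a real node sends and receives $O(n+N+kN^2/n)\le n^{1+o(1)}$ messages per depth, which takes $n^{o(1)}$ rounds. The same bound holds for sending the final flow values to the endpoints of the edges.
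\end{proof}

\section{Maximum Flow}\label{sc:flow}
We combine Theorem~\ref{thm:route} with flow rounding and with Gabow's capacity scaling~\cite{Gab85}. The same algorithm proves both of our main theorems.

\ThmFlow*
\ThmParallel*

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:parallel}]
For $i=\lfloor\log_2U\rfloor,\dots,0$, stage $i$ computes an integral maximum flow for the capacities $\lfloor u/2^i\rfloor$. It starts from twice the flow of the preceding stage, or from the zero flow in the first stage. This flow is feasible. In a minimum cut of the preceding stage, every edge gains at most one unit of residual capacity. So the maximum flow value $F^*$ of the residual graph is at most $m\le n^2$, and this is also true in the first stage.

Let $M$ be the smallest power of two with $M\ge3n$, and let $\Gamma$ be the smallest power of two with $\Gamma\ge\beta^L$. A stage repeats the following steps $O(\Gamma\log n)$ times.
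\begin{enumerate}
\item We form the residual graph, combine parallel edges, delete edges of capacity zero, and truncate all capacities at $n^2$. This does not change $F^*$. We then multiply the capacities by $M$, so that they lie in $[3n,n^4]$.
\item For every power of two $F$ with $1\le F\le n^2$, we run the algorithm of Theorem~\ref{thm:route} on the demand that sends $MF$ units from $s$ to $t$. We check whether the output is an integral flow that routes this demand with congestion $\Gamma$. We keep the output for the largest $F$ that passes the check. If none passes, we skip the next step.
\item We divide this flow by $M\Gamma$, cancel flow on opposite edges, and round the result using Lemma~\ref{lm:round} with $\Delta=1/(M\Gamma)$. We augment the current flow by the rounded flow.
\end{enumerate}
After the division the flow respects the residual capacities. These are integers, so the rounded flow respects them too. If $F^*\ge1$, then w.h.p.\ the largest power of two that is at most $F^*$ passes the check. The augmentation then has value at least $F^*/(2\Gamma)$. After $O(\Gamma\log n)$ repetitions we thus have $F^*<1$ w.h.p., which means $F^*=0$.

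At the end of a stage we compute the set of vertices reachable from $s$ in the residual graph, by repeated squaring. If it contains $t$, we run the stage again from the current flow. The output is therefore always a maximum flow, and the last reachable set is a minimum cut. The expected number of reruns is $O(n^{-c}\log U)$, so by Markov's inequality there are w.h.p.\ at most $\log U$ of them.

A stage makes $n^{o(1)}$ calls to Theorem~\ref{thm:route} and Lemma~\ref{lm:round}, which gives the stated bounds. In the congested clique, both endpoints of an edge maintain its capacity and its flow locally. Only numbers of $O(\log n)$ bits are communicated, however large $U$ is.
\end{proof}

\section{Vertex Capacitated Maximum Flow}\label{sc:vertex}
The $n^{o(1)}$ overhead in Section~\ref{sc:routing} is caused by the congestion in Lemma~\ref{lm:relax}. If the edges have no capacities, we do not need that lemma. In this section every vertex, including $s$ and $t$, has a capacity that bounds the flow through it.

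\ThmVertex*
\begin{proof}
We replace each vertex $v$ by a bounded edge $(v^{\mathrm{in}},v^{\mathrm{out}})$ with the capacity of $v$, and each edge $(v,w)$ by a free edge $(v^{\mathrm{out}},w^{\mathrm{in}})$. This network has size $O(n)$. We show how to send a given integral value $F$ from $s^{\mathrm{in}}$ to $t^{\mathrm{out}}$ w.h.p., if this is possible. Since the output can be checked, binary search then finds the maximum.

Theorem~\ref{thm:few} gives extendable values on the bounded edges. What remains is an integral demand that is routable on the free edges. In the graph formed by these edges, no vertex has both an incoming and an outgoing edge.

We apply the block recursion of Theorem~\ref{thm:route} to this graph, but cut every part in two, so that the depth of the recursion is $\lceil\log_2(2n)\rceil$. To split the demand $\sigma$ of a block, we take the disjoint union of its at most four subblocks, with all edges free. We add the link edges of Lemma~\ref{lm:split}, and give the links into $v$ the interval $[-|\sigma(v)|,|\sigma(v)|]$. All free edges at a vertex point the same way, so the restrictions of a flow that routes $\sigma$ respect these intervals. Hence the network has a feasible flow.

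One call to Theorem~\ref{thm:few} gives integral demands that sum to $\sigma$ and are routable in the subblocks. Their entries are no larger in absolute value than those of $\sigma$, so all numbers remain polynomially bounded.

Level $d$ of the recursion consists of at most $4^d$ parallel calls, each with $\Ot(1)$ matrix operations of size $\Ot(n/2^d)$. By Lemma~\ref{lm:ops}, the total depth is $\poly\log n$ and the total work is $\sum_d\Ot\bigl(4^d(n/2^d)^\tau\bigr)=\Ot(n^\tau)$.
\end{proof}

\end{document}
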